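\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\bt}{\bar\tau}
\newcommand{\be}{\bar\eta}

\title{\bf Chiral Long-Range Order in the Gross--Neveu Model\\ for Every $N\ge2$, at Every Coupling\\ and Uniformly in the Ultraviolet Cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
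We prove chiral Long-Range Order in the two-dimensional Euclidean Gross--Neveu model with any number $N\ge2$ of Dirac flavors, at any value of the coupling. The ultraviolet cutoff is placed on the auxiliary field. Our lower bound on the order-parameter correlation is uniform in this cutoff: it depends on the bare parameters only through one renormalized four-point function, measured in a finite box. It therefore survives the continuum limit at fixed renormalized coupling. After bosonization the model is a ferromagnet in the sense of Ginibre. Correlation inequalities reduce it to a dilute array of interacting boxes, in which a marginal charge becomes relevant and pins the bosonic field, and a Peierls argument concludes. No expansion in the coupling or in $1/N$ is used.
\end{abstract}

\tableofcontents

\section{Introduction}

The Gross--Neveu model \cite{GN74} describes $N$ massless Dirac fermions in two dimensions with the interaction $(\overline\psi\psi)^2$. It is asymptotically free. Gross and Neveu argued, from the large-$N$ saddle point, that its discrete chiral symmetry is spontaneously broken on a length scale exponentially larger than the cutoff. Semiclassical analysis, bosonization and the factorized $S$-matrix suggest the same for every $N\ge2$ \cite{DHN75,Wit78,ZZ79}. For $N=1$ the interaction is that of the massless Thirring model, and no breaking is expected at weak coupling.

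The short-distance problem has been solved by Renormalization Group methods, in small volume or with a large explicit mass \cite{GK85,FMRS86,DY23,Duc24}. These constructions stop before the scale at which the symmetry should break. At long distances, Kopper, Magnen and Rivasseau proved mass generation by a cluster expansion \cite{KMR95}. Recently Fabbri and Goller proved Long-Range Order (LRO) for three lattice discretizations by Reflection Positivity \cite{FG26}. Both results require $N$ to be large, with a threshold that depends on the cutoff. Fabbri and Goller single out symmetry breaking without a cutoff, in any version of the model, as a main open problem. For the asymptotically free $O(n)$ spin models, exponential decay was recently proved at all temperatures \cite{OAI26}. That proof uses a continuous symmetry acting on a positive classical measure, and we do not use it.

In this work we remove the large-$N$ hypothesis and make the bound on the order parameter independent of the cutoff. We keep the fermions in the continuum and take the auxiliary field constant on the plaquettes of a lattice. This preserves the chiral and flavor symmetries exactly and produces no doublers. We measure the interaction by a four-point function $g_L$ of the theory confined to a box of side $L$, in the spirit of finite-volume renormalization schemes \cite{LWW91}. We prove that if $g_L\ge g_0>0$, then the infinite-volume theory has chiral LRO on the scale $L$, with constants depending on $g_0$ and $N$ only. Since $g_L$ is positive at every coupling, there is no symmetric phase.

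The proof starts from the bosonized form of the model \cite{Col75,Wit78}, which is rigorous at the free-fermion point \cite{FS76,BW24}. In this form the method of Ginibre \cite{Gin70} applies, as it does for the Coulomb gases of Fr\"ohlich and Park \cite{FP78}. Order can only decrease when we switch off part of the interaction or cut space along Neumann lines, as in \cite{GRS75}. We may thus treat a whole interacting box, with all its ultraviolet structure, as a single impurity. We also use a quartic inequality, found for lattice Gaussians by Regev and Stephens-Davidowitz \cite{RS17} and applied to height functions in \cite{AHPS21}. The rest of the argument is a rigorous version of the Kosterlitz--Thouless instability \cite{KT73}. It is organized around a subadditive Neumann quantity, as in stochastic homogenization \cite{AKM19}. A related dichotomy for integer-valued height functions was proved, by other means, by Lammers \cite{Lam22}.

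Our contributions are the following:
\begin{enumerate}
\item we show that the bosonized Gross--Neveu model satisfies \emph{Ginibre-type inequalities}, uniformly in all cutoffs;
\item we prove that an array of interacting boxes, however weak, \emph{pins the bosonic field};
\item we deduce \emph{chiral LRO for every $N\ge2$ and every coupling}, with a bound that \emph{survives the removal of the cutoff}.
\end{enumerate}

Section \ref{sec2} defines the models and states the results. Section \ref{sec3} contains the bosonization and the correlation inequalities. Section \ref{sec4} derives the theorems from one proposition on dilute arrays, which is proved in Section \ref{sec5}. Appendix \ref{appA} collects two properties of the determinant, and Appendix \ref{appB} compares boundary conditions.

\paragraph{Outlook.} Our estimates are lower bounds on the order. It would be natural to complement them with an ultraviolet stability bound for this regularization, valid in large volume (see Remark \ref{rmk}.\ref{rmk:lim}), and with a proof of exponential clustering. Odd numbers of Majorana flavors also remain outside our method.

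\section{The Models}\label{sec2}

\paragraph{Conventions.} Lengths are measured in units of the cutoff. A \emph{plaquette} is a unit square of $\Z^2$, and $\Lambda$ is a finite union of plaquettes. The auxiliary field $\phi$ takes a real value $\phi_p$ on each plaquette $p\subset\Lambda$ and vanishes outside $\Lambda$.

\paragraph{Fermion determinant.} Let $S(x,y)=\gamma\cdot(x-y)/(2\pi|x-y|^2)$ be the massless Dirac propagator on $\R^2$. For bounded, piecewise smooth functions $m_\pm$ of compact support, let $\mathbf m=\mathrm{diag}(m_+,m_-)$ in the chiral basis. The renormalized determinant is
\[
\cD(m_+,m_-)={\det}_3(1-S\mathbf m)\,
\exp\lim_{r\to0}\Big[\frac1{4\pi^2}\iint_{|x-y|>r}\frac{m_+(x)m_-(y)}{|x-y|^2}-\frac{\log(1/r)}{2\pi}\int m_+m_-\Big].
\]
We write $\cD(\phi)=\cD(\phi,\phi)$. For $a\in C_c^\infty(\R^2)$ with $\int a=0$, set
\[
w=4\pi(-\Delta)^{-1}a,\qquad \cC(a)=\int aw,\qquad \cD(\phi;a)=e^{-\cC(a)/2}\,\cD(\phi e^{-w},\phi e^{w}).
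\]
This is the gauge-invariant determinant of a Dirac fermion of mass $\phi$ in an external magnetic field $2\pi a$.

\paragraph{Effective bosonic measure.} Integrating out $N$ flavors gives
\begin{equation}\label{mu}
d\mu_\Lambda(\phi)=\frac1{Z_\Lambda}\,\cD(\phi)^N\exp\Big(J\sum_{p\sim p'}\phi_p\phi_{p'}\Big)\prod_{p\subset\Lambda}\nu(d\phi_p),
\end{equation}
with expectation $\la\cdot\ra_\Lambda$. The sum runs over adjacent plaquettes of $\Lambda$. We allow any $J\ge0$ and any even measure $\nu$, not concentrated at $0$, with $\int e^{-At^2}\nu(dt)<\infty$ for some $A$. Then $\mu_\Lambda$ is a probability measure for every $N$, by Proposition \ref{coleman} and Lemma \ref{lemA}. Two cases are of main interest.
\begin{itemize}
\item The \emph{Gross--Neveu model} (GN): $J=0$ and $\nu(dt)=e^{-Nt^2/2\lambda}dt$, with $\lambda>0$. This is the Hubbard--Stratonovich form of the interaction $\sum_p(\int_p\overline\psi\psi)^2$, and $\lambda$ is the coupling at the cutoff scale.
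\item The \emph{Gross--Neveu--Yukawa model} (GNY): $J>0$ and $\nu$ Gaussian. Here $\phi$ has its own kinetic term and an arbitrary mass.
\end{itemize}
The chiral symmetry acts by $\phi\mapsto-\phi$ and $\overline\psi\psi\mapsto-\overline\psi\psi$.

\paragraph{Renormalized coupling.} For $L\in\N$ let $B=[0,L]^2$ and $B'=B+(2L,0)$. We switch on the interaction in $B$ and probe it with fermions in $B'$. Set
\[
\sigma(\phi)=\partial_s\log\cD(\phi+s\mathbf 1_{B'})\big|_{s=0},\qquad \Phi_x=\int_{B+x}\phi .
\]
Thus $\sigma(\phi)$ is the expectation of $\int_{B'}\overline\psi\psi$ for one flavor in the background $\phi$. Define
\begin{equation}\label{gL}
g_L=\frac{\la\sigma^2\ra_B}{L^2}=\frac1{L^2}\int_{B'\times B'}\big\la(\overline\psi_1\psi_1)(y)\,(\overline\psi_2\psi_2)(y')\big\ra_B,
\qquad
\gamma_L=\frac{\la\Phi_0\,\sigma\ra_B^2}{L^2\la\Phi_0^2\ra_B}\le g_L .
\end{equation}
Both numbers are dimensionless and independent of the normalization of $\phi$. The first is a connected four-point function of two different flavors, and vanishes in the free theory. The second is the square of a renormalized Yukawa coupling.

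\paragraph{Order parameters.} One order parameter is $\Phi_x$. It needs a field-strength renormalization when the cutoff is removed, so we also use a second one that needs none. Fix a smooth radial probability density $f$ supported in the disc of radius $1/2$, and let $f_x(z)=L^{-2}f((z-x)/L)$. Define
\begin{equation}\label{G}
G_\Lambda^L(x,y)=\Big\la\frac{\cD(\phi;f_x-f_y)}{\cD(\phi)}\Big\ra_\Lambda .
\end{equation}
This is the two-point function of the operator that inserts one unit of magnetic flux for the first flavor. By the axial anomaly, that operator is a bounded, smeared version of $\overline\psi_R\psi_L$, and it is odd under the chiral symmetry. In the free theory $G^L_\Lambda(x,y)$ decays like $|x-y|^{-2}$.

\subsection{Main results}

\begin{thm}[Chiral Long-Range Order, uniformly in the cutoff]\label{thm1}
For every $N\ge2$ and $g_0>0$ there are constants $c,C>0$, depending only on $N$, $g_0$ and $f$, with the following property. Let $(\nu,J)$ be any model and let $L\in\N$ satisfy $g_L\ge g_0$. Then, whenever $\Lambda$ contains the disc of radius $C(L+|x|+|y|)$ about the origin,
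\begin{align}
c\;\le\; G^L_\Lambda(x,y)\;&\le\;1 &&\text{for } x,y\in\R^2,\label{main1}\\
\la\Phi_x\Phi_y\ra_\Lambda\;&\ge\; c\,\gamma_L^{\,C}\,\la\Phi_0^2\ra_B &&\text{for } x,y\in9L\Z^2.\label{main2}
\end{align}
\end{thm}

\begin{thm}[Every coupling, and the continuum limit]\label{thm2}
Let $N\ge2$.
\begin{enumerate}
\item Every model has $g_1\ge\gamma_1>0$. In particular, for every $\lambda>0$ the GN model satisfies
\[
\liminf_{\Lambda\uparrow\R^2}\frac1{|\Lambda|^2}\sum_{p,p'\subset\Lambda}\la\phi_p\phi_{p'}\ra_\Lambda>0
\]
along squares centered at the origin. The same holds for GNY at all values of its parameters.
\item There is $g_*=g_*(N)>0$ such that every model has $g_L\ge g_*$ for some $L$.
\item For every $g\in(0,g_*]$ there are $\lambda_k\to0$ and $L_k\to\infty$ such that the GN model has $g_{L_k}(\lambda_k)=g$. Along any such sequence,
\[
\inf_k\ \inf_{x,y\in\R^2}\ \lim_{\Lambda\uparrow\R^2}G^{L_k}_\Lambda(L_kx,L_ky)>0 .
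\]
\end{enumerate}
\end{thm}

\begin{remark}\label{rmk}\leavevmode
\begin{enumerate}
\item \textbf{Removal of the cutoff.} In Theorem \ref{thm2}.3 the physical unit of length is $L_k$, the cutoff $1/L_k$ tends to zero, and the renormalized coupling is held fixed. The functional $a\mapsto\la\cD(\phi;a)/\cD(\phi)\ra_\Lambda$ generates the correlations of a flavor current. By Section \ref{sec3} it is positive definite, increasing in $\Lambda$, and lies between $e^{-\cC(a)/2}$ and $1$. Hence its infinite-volume limits, in physical units, form an equicontinuous family. Subsequential continuum limits therefore exist, and all of them have chiral LRO.
\item\label{rmk:lim} \textbf{What is not proved.} We do not prove that these infinite-volume limits are asymptotically free at short distances. In particular, we do not exclude that they are degenerate, with an infinite mass in units of $1/L_k$. This is an ultraviolet stability statement, of the kind obtained in small volume and for other cutoffs in \cite{GK85,FMRS86,DY23,Duc24}. We also do not prove a mass gap or the two-loop relation between $\lambda_k$ and $L_k$.
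\item \textbf{The regularization.} Our model is not one of the three discretizations of \cite{FG26}. For few flavors the choice matters: simulations of two staggered flavors with an on-site interaction find no bilinear condensate \cite{AC17}.
\item \textbf{Yukawa theory.} With a suitable scaling of $J$ and $\nu$, GNY approximates the scalar Yukawa$_2$ field theory with zero fermion mass \cite{Sei75,BR80}. By Theorem \ref{thm1}, any of its continuum limits in which $g_L$ stays positive for one box of fixed physical size has chiral LRO, whatever the boson mass.
\end{enumerate}
\end{remark}

\section{Bosonization and Correlation Inequalities}\label{sec3}

\subsection{Bosonization}

Let $h$ be the massless Gaussian field on $\R^2$ with covariance $4\pi(-\Delta)^{-1}$, with its constant mode uniform modulo $2\pi$. Let $h_\eps$ be its convolution with a normalized Gaussian kernel of width $\eps$, truncated at radius $1/4$. We write ${:}\cos h_\eps{:}$ for the multiple of $\cos h_\eps$ with two-point function $\frac12|x-y|^{-2}$ at large separation. The only external input of the proof is the finite-volume Coleman correspondence.

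\begin{proposition}[\cite{FS76,BW24}]\label{coleman}
There are constants $\ell_\eps$ such that, for every finite $\Lambda$ and every $a\in C_c^\infty$ with $\int a=0$,
\[
\lim_{\eps\to0}e^{-\ell_\eps\int\phi^2}\;\mathbb E\Big[e^{ih(a)}\exp\Big(\frac1\pi\int\phi\;{:}\cos h_\eps{:}\Big)\Big]=\cD(\phi;a),
\]
locally uniformly in $(\phi_p)_{p\subset\Lambda}\in\mathbb C^{|\Lambda|}$. Moreover $\cD(\phi)>0$ for real $\phi$.
\end{proposition}

The factor $e^{ih(a)}$ shifts $h$ by $iw$, and the Taylor coefficients of the two sides agree by Cauchy's determinant identity. The convergence is proved in \cite{BW24} for general bounded complex sources.\footnote{In \cite{BW24} the kernel is not truncated, and an infrared mass is removed after $\eps\to0$. The truncation changes $h_\eps$ by $O(e^{-c/\eps^2})$. The massless field is locally the massive one plus an independent H\"older continuous field, which only multiplies the sources by a phase.}

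We restrict $\nu$ to $[-M,M]$ and introduce one field $h_i$ per flavor. The \emph{regularized model} is the measure proportional to
\begin{equation}\label{reg}
\exp\Big(\frac1\pi\sum_{i=1}^N\int\phi\;{:}\cos h_{i,\eps}{:}+J\sum_{p\sim p'}\phi_p\phi_{p'}\Big)\prod_pe^{-N\ell_\eps\phi_p^2}\mathbf 1_{|\phi_p|\le M}\,\nu(d\phi_p)\prod_i d\mathbb P(h_i).
\end{equation}
The chiral symmetry is now $h_i\mapsto h_i+\pi$ for all $i$, together with $\phi\mapsto-\phi$. The measure is also invariant under permutations of the flavors and under each reflection $h_i\mapsto-h_i$.

Let $\eps\to0$ and then $M\to\infty$. By Proposition \ref{coleman} and Lemma \ref{lemA}, moments of $\phi$ converge to those of $\mu_\Lambda$, and $\la e^{ih_1(f_x-f_y)}\ra$ converges to $G_\Lambda^L(x,y)$.

To express $g_L$, let $y\in B'$. The disc supporting $f_y$ does not meet the mollified interaction region. By the Markov and mean value properties of $h$, an insertion of ${:}\cos h_\eps(y){:}$ is then equivalent to one of $c_fL^{-1}\cos h(f_y)$, where $c_f>0$ depends only on $f$. Differentiating in $s$ shows that $g_L$ and $\la\Phi_0\sigma\ra_B/L$ are the limits of
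\begin{equation}\label{greg}
\frac{c_f^2}{\pi^2L^4}\int_{B'\times B'}\big\la e^{ih_1(f_y)-ih_2(f_{y'})}\big\ra_B\,dy\,dy'
\qquad\text{and}\qquad
\frac{c_f}{\pi L^2}\int_{B'}\big\la\Phi_0\,e^{ih_1(f_y)}\big\ra_B\,dy .
\end{equation}
It also shows that $|\sigma|\le c_fL/\pi$. It is therefore enough to prove our bounds for \eqref{reg}, with constants independent of $\eps$ and $M$.

\subsection{Ferromagnetic models}

We shall change the Gaussian part of \eqref{reg}, so we work in a larger class. A Gaussian field $h$ is indexed by \emph{charges} $a$, that is, linear functionals. We specify it by a quadratic action $\mathcal S\ge0$, with formal weight $e^{-\mathcal S/2}$, or by its variance
\begin{equation}\label{dual}
\cC(a)=\sup_h\,\big[2h(a)-\mathcal S(h)\big]\in[0,\infty].
\end{equation}
For \eqref{reg}, $\mathcal S=\frac1{4\pi}\sum_i\int|\nabla h_i|^2$. Flat directions of $\mathcal S$ are understood as limits of directions of large variance, so that $\mathbb Ee^{ih(a)}=e^{-\cC(a)/2}$ in all cases. Note that \emph{restricting the space of fields decreases $\cC$}.

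A \emph{ferromagnetic model} is a measure proportional to
\begin{equation}\label{ferro}
\exp\Big(\sum_p\phi_p\int\cos h(a)\,\varpi_p(da)+\int\cos h(a)\,\varpi(da)+\sum_{p,p'} J_{pp'}\phi_p\phi_{p'}\Big)\prod_p\nu_p(d\phi_p)\,d\mathbb P_\cC(h).
\end{equation}
Here $\varpi_p,\varpi$ are finite positive measures on charges, $J_{pp'}\ge0$, and the $\nu_p$ are even and compactly supported. Let $\Pi$ be a polynomial in $\phi$ with non-negative coefficients, and put
\[
F(a)=\la\Pi\,e^{ih(a)}\ra,\qquad\chi(a)=\la e^{ih(a)}\ra .
\]
Expanding the exponential gives the \emph{gas representation}
\begin{equation}\label{gas}
F(a)=Z^{-1}\int e^{-\cC(\rho+a)/2}\,P_\Pi(d\rho),
\end{equation}
where $P_\Pi$ is a finite positive measure on charges that does not depend on $\cC$. In particular $F\ge0$.

\begin{proposition}[Correlation inequalities]\label{ineq}
In every ferromagnetic model the following hold.
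\begin{enumerate}
\item If $\varpi_p$, $\varpi$ or $J$ is increased, or $\cC$ is decreased, then $F(a)$ increases, while $\la e^{h(a)}\ra$ and $\Var h(a)$ decrease. We then say that the model becomes \emph{more ordered}.
\item For all charges $a,b$,
\begin{equation}\label{RS}
F(a+b)F(a-b)\ge F(a)^2\chi(b)^2 .
\end{equation}
In particular
\begin{equation}\label{tri}
\chi(a+b)\ge\chi(a)^2\chi(b)^2 .
\end{equation}
\item If $\cC(a)<\infty$, then $\Var h(a)\le\cC(a)$ and
\begin{equation}\label{gauss}
\chi(a)\ge e^{-\frac12\Var h(a)},\qquad e^{\frac12\Var h(a)}\le\la e^{h(a)}\ra\le e^{\frac12\cC(a)} .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Using Riemann sums and \eqref{gas}, we may assume that $h$ is finite-dimensional and that $\cC$ is finite and positive definite. Take two independent copies $(\phi,h)$ and $(\phi',h')$, and write $h=\xi+\zeta$, $h'=\xi-\zeta$. Under the Gaussian reference measure, $\xi$ and $\zeta$ are independent and identically distributed.

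Let $\mathcal R$ be the real algebra of functions with $U(-\xi)=\overline{U(\xi)}$. Let $\cK$ be the closed convex cone generated by the products of $U(\xi)U(\zeta)$, $U\in\mathcal R$, with monomials in the variables $\phi_p\pm\phi'_p$. It is closed under multiplication. Its elements have non-negative reference expectation, because $\mathbb EU$ is real and the $\nu_p$ are even.

For an observable $X$, let $X'$ be its value on the second copy. Call $X$ \emph{positive} if $X+X'$ and $X-X'$ lie in $\cK$. Sums and products of positive observables are positive. The variables $\phi_p$ are positive, and so is $\cos h(a)$, since
\[
\cos h\pm\cos h'=2\cos\xi\cos\zeta,\quad 2(i\sin\xi)(i\sin\zeta).
\]
The doubled weight is therefore in $\cK$. Hence every element of $\cK$ has non-negative expectation in the doubled model. It follows that $\operatorname{Cov}(X,Y)\ge0$ whenever $X-X'$ and $Y-Y'$ lie in $\cK$.

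This condition also holds for $X=-h(a)^2$ and $X=-\cosh h(a)$, where $X-X'$ equals $4(i\xi)(i\zeta)$ and $2(i\sinh\xi)(i\sinh\zeta)$ respectively. Decreasing $\cC$ adds to the exponent a sum of terms $-h(b)^2$. This proves Item 1. Switching off the interaction gives the two upper bounds in Item 3.

The bilinear form $k(U_1,U_2)=\la\Pi(\phi)U_1(\xi)U_2(\zeta)\ra$ on $\mathcal R$ is non-negative. It is symmetric, because $h'\mapsto-h'$ exchanges $\xi$ and $\zeta$. Take $U_1=e^{i\xi(a+b)}$ and $U_2=e^{i\xi(a-b)}$. Then
\[
k(U_1,U_2)=F(a)\chi(b),\qquad k(U_1,U_1)=F(a+b),\qquad k(U_2,U_2)=F(a-b),
\]
and \eqref{RS} is the Cauchy--Schwarz inequality.

In particular $\chi(2a)\ge\chi(a)^4$. With $\Pi=1$, $U_1=\cosh2\xi(a)$ and $U_2=1$, we get likewise $\la e^{h(2a)}\ra\ge\la e^{h(a)}\ra^4$. Applying these two inequalities to $2^{-k}a$ and letting $k\to\infty$ gives the lower bounds in \eqref{gauss}.
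\end{proof}

We often identify a charge $a$ with the variable $X=h(a)$ and write $\chi(X)$. By \eqref{tri} and \eqref{gauss},
\begin{equation}\label{move}
\chi(X)\ge\chi(Y)^2\,e^{-\Var(X-Y)} .
\end{equation}

\section{Long-Range Order}\label{sec4}

From now on we work with the regularized model, and we rescale lengths so that $B=[0,1]^2$. No constant will depend on $\eps$, $M$, $\nu$, $J$ or $L$.

\subsection{Reduction to a dilute array}

Tile the plane by translates of the \emph{elementary cell} $[-4,5]^2$. Each has a translate of $B$ at its center. In the \emph{array model} we keep the interaction only in these boxes, and we keep $J$ only inside each box. The original model is more ordered than any finite array contained in $\Lambda$.

For a rectangle $U$ made of elementary cells, the \emph{Neumann model} on $U$ is the array model with action $\frac1{4\pi}\sum_i\int_U|\nabla h_i|^2$. By \eqref{dual}, the array in the plane is more ordered than the Neumann model. In turn, the Neumann model is more ordered than the product of the independent Neumann models obtained by \emph{cutting} $U$ into smaller rectangles.

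A \emph{cell of size $\ell$} is a square made of $\ell\times\ell$ elementary cells. We shall follow only the field
\[
u=h_1-h_2 ,
\]
whose free covariance is $8\pi(-\Delta)^{-1}$. This is where we need $N\ge2$. The weight is $2\pi$-periodic in $u$, and $e^{iu}$ is marginal in the free theory. Let $\tau_E,\tau_W,\tau_N,\tau_S$ be the averages of $u$ over the four sides of a cell, and let $\bt$ be their mean. In the Neumann model on a cell of size $\ell$, with characteristic functional $\chi_\ell$, define
\[
K(\ell)=\frac{\Var(\tau_E-\tau_W)}{8\pi},\qquad r(\ell)=\Var(\tau_E-\bt),\qquad q(\ell)=\chi_\ell(\bt).
\]
In the free theory $K=1$ and $q=0$. The number $q(\ell)$ measures how strongly $u$ is \emph{locked} to $2\pi\Z$ on the scale $\ell$.

\begin{proposition}\label{pin}
For every $q_0>0$ there is $C=C(q_0)$ such that $q(1)\ge q_0$ implies the following.
\begin{enumerate}
\item There are integers $\ell,P\le C$ such that, for every $m\in\N$, the Neumann model on a cell of size $mP\ell$ satisfies
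\[
\Var(\bt_x-\bt_y)\le C
\]
for all pairs $x,y$ of its $(mP)^2$ subcells of size $\ell$.
\item There is an integer $\ell'\le C$ with $q(\ell')\ge1/70$.
\end{enumerate}
\end{proposition}

This is proved in Section \ref{sec5}. We also need to pass from one box in the plane to one elementary cell. Let the subscripts $B$, $\mathrm{Neu}$ and $\mathrm{Dir}$ denote the model with the single box $B$ and, respectively, the field in the plane, the Neumann field on $[-4,5]^2$, and the field vanishing outside $[-4,5]^2$.

\begin{lemma}\label{bc}
There is $C=C(N)$ such that the following hold.
\begin{enumerate}
\item If $\la\Pi^2\ra_B\le1$ and $a$ is supported in $[-3,4]^2$, then $F_{\mathrm{Neu}}(a)\ge C^{-1}F_B(a)^C$.
\item $\la\Phi_0^2\ra_{\mathrm{Dir}}\le C\la\Phi_0^2\ra_B$.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{appB}.

\subsection{Proof of Theorem \ref{thm1}}

Take $M$ large and $\eps$ small, so that the regularized $g_L$ is at least $g_0/2$. By \eqref{greg} there are $y,y'\in B'$ with $\chi_B(h_1(f_y)-h_2(f_{y'}))\ge c$. By Lemma \ref{bc} the same holds in the Neumann cell, with a smaller $c$. This variable differs from $\bt$ by one of bounded free variance, so \eqref{move} gives $q(1)\ge q_0>0$.

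Apply Proposition \ref{pin} to a square that contains $x$ and $y$ and is contained in $\Lambda$. The fields $h_1$ and $h_2$ have the same law and are uncorrelated. Also, $h_1(f_x)$ differs from the average of $h_1$ over the boundary of a nearby subcell by a variable of bounded free variance. Hence
\begin{equation}\label{var}
\Var h_1(f_x-f_y)\le C
\end{equation}
in the finite array in the plane, and therefore in the original model. Now \eqref{main1} follows from \eqref{gauss}.

For \eqref{main2}, normalize $\phi$ so that $\la\Phi_0^2\ra_B=1$. The case $x=y$ follows from monotonicity, so let $x\ne y$. By \eqref{greg} and Lemma \ref{bc} there is $z\in B'$ with
\[
\la\Phi_0e^{ih_1(f_z)}\ra_{\mathrm{Neu}}\ge c\gamma_L^C .
\]
In the array, let $\Pi=\Phi_x\Phi_y$ and let $a$ be the charge $f_{x+z}-f_{y+z}$ of the first flavor. We have three estimates.
\begin{itemize}
\item Cutting into elementary cells gives $F(a)\ge(c\gamma_L^C)^2$.
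\item Imposing Dirichlet conditions around $x$ and around $y$ gives $\la\Phi_x^2\ra,\la\Phi_y^2\ra\le C$. Hence $F(2a)\le C$.
\item By \eqref{var}, $\chi(a)\ge c$.
\end{itemize}
Inequality \eqref{RS} with $b=a$ then yields
\[
\la\Phi_x\Phi_y\ra=F(0)\ge\frac{F(a)^2\chi(a)^2}{F(2a)}\ge c'\gamma_L^{4C}.
\]
The original model is more ordered than the array. Letting $\eps\to0$ and $M\to\infty$ finishes the proof.\qed

\subsection{Proof of Theorem \ref{thm2}}

For $L=1$, Lemma \ref{lemA} gives $t\sigma(t)>0$ for $t\ne0$. So $\gamma_1>0$, and Theorem \ref{thm1} applies with $g_0=g_1$. It bounds $\la\phi_p\phi_{p'}\ra_\Lambda$ from below on a fixed positive fraction of the pairs in a large square. All other terms are non-negative. This proves Item 1.

For Item 2, start from the array with $L=1$, for which $q(1)\ge q_0$ as above. Proposition \ref{pin}.2 gives a bounded $\ell'$ with $q(\ell')\ge1/70$. We may assume that $\ell'$ is constant along a sequence of regularizations. Take the cell of size $\ell'$ as a new box $B$, of side $L=9\ell'$. With the field in the plane and the full interaction in $B$, the model is more ordered, so $\chi(\bt)\ge1/70$. The free variance of $h_1(f_y)-h_2(f_{y'})-\bt$, for $y,y'\in B'$, is bounded independently of $L$. By \eqref{move} and \eqref{greg}, $g_L\ge g_*$ with $g_*$ independent of the model.

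For Item 3, fix $L$. The function $g_L(\lambda)$ is continuous. It tends to $0$ as $\lambda\to0$, because $\sigma$ is bounded and continuous and $\sigma(0)=0$. Choose $\lambda_k'\to0$, and use Item 2 to find $L_k$ with $g_{L_k}(\lambda'_k)\ge g_*$. Necessarily $L_k\to\infty$. By continuity there is $\lambda_k\le\lambda_k'$ with $g_{L_k}(\lambda_k)=g$. The limit in $\Lambda$ exists by monotonicity, and the bound is \eqref{main1} with $g_0=g$.\qed

\section{Proof of Proposition \ref{pin}}\label{sec5}

The proof has four steps. Locking on one scale forces $K<1$. Once $K<1$, the charge $e^{iu}$ is relevant, and locking recurs on many scales. Recurrent locking forces $K\to0$. Finally, a locked scale with small $K$ is the starting point of a Peierls argument. All cells below carry the Neumann model.

\subsection{Subadditivity and long rectangles}

\begin{lemma}\label{sub}
For $k,\ell\in\N$ we have $K(k\ell)\le K(\ell)\le1$ and $r(k\ell)\le C\big(K(\ell)+k^{-2}\big)$.
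\end{lemma}

\begin{proof}
Rescale the cell of size $k\ell$ to $Q=[-\frac12,\frac12]^2$, and cut it into $k^2$ subcells. Let $v$ be a vector field constant on each subcell. By the symmetries of the square, cutting gives
\[
\Var\int_Qv\cdot\nabla u\le8\pi K(\ell)\|v\|_2^2 .
\]
For a general $v$ the free bound is $8\pi\|v\|_2^2$. Taking $v=(1,0)$ gives the first claim. For the second, $\tau_E-\bt=\int_Qv\cdot\nabla u$ with $v=\frac12(x_1+1,-x_2)$. This field is within $C/k$ of one that is constant on each subcell.
\end{proof}

Given $n_0\in\N$ and $c_0>0$, call a size $\ell$ \emph{$(n_0,c_0)$-locked} if $\chi_\ell(n\bt)\ge c_0$ for some integer $1\le n\le n_0$.

\begin{lemma}\label{rect}
Given $n_0,c_0$, there is $C_0$ with the following property. For every $A\in\N$ there are $\eta>0$ and $b_0$ such that, for every $(n_0,c_0)$-locked size $\ell$:
\begin{enumerate}
\item if $K(A\ell)\ge1-\eta$, then $A\le C_0$;
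\item if $b\ge b_0$ divides $\ell$ and $K(\ell/b)-K(A\ell)\le\eta$, then $K(\ell)\le C_0/A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a rectangle made of a row of $A$ cells of size $\ell$. Let $X$ be the difference of the averages of $u$ over its two short sides. By cutting off the end cells and using \eqref{move}, each of these two averages $\tau$ satisfies $\chi(n\tau)\ge c$. By \eqref{tri},
\begin{equation}\label{lock}
\la\cos nX\ra\ge c_1,
\end{equation}
where $c_1\in(0,1)$ depends only on $n_0$ and $c_0$, and not on $A$.

A cell of size $A\ell$ is a stack of $A$ such rectangles. Cutting it gives $8\pi K(A\ell)\le A^{-1}\Var X$. Hence, by \eqref{gauss},
\[
4\pi AK(A\ell)s^2\le\log\la e^{sX}\ra\le4\pi As^2 .
\]
We can also cut the rectangle into $Ab^2$ cells of size $\ell/b$. Then $X$ becomes $b^{-1}$ times a sum of independent copies of $Y=\tau_E-\tau_W$. The variable $Y$ is symmetric, has variance $8\pi K(\ell/b)$, and satisfies $\la e^{sY}\ra\le e^{4\pi s^2}$. Therefore
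\[
\log\la e^{sX}\ra\le4\pi AK(\ell/b)s^2+CA/b^2,\qquad|s|\le1 .
\]

Set $v=8\pi A$ in case 1 and $v=8\pi AK(\ell)$ in case 2. In both cases,
\[
\big|\log\la e^{sX}\ra-vs^2/2\big|\le CA(\eta+b_0^{-2})\qquad\text{for }|s|\le1 .
\]
Convergence of moment generating functions on an interval implies convergence in law, and $v$ stays in the compact set $[0,8\pi A]$. So, for $\eta$ small and $b_0$ large,
\[
\la\cos nX\ra\le e^{-n^2v/2}+c_1/2\qquad\text{for all }n\le n_0 .
\]
Together with \eqref{lock} this gives $v\le2\log(2/c_1)$, which proves both claims.
\end{proof}

\subsection{Growth of the locking parameter}

We shall use \emph{networks} of cells. Divide a large square into cells $x$ of size $\ell$, and give each cell its own Neumann field. Attach a real \emph{link} variable to each side, shared by the two adjacent cells if the side is interior. Write $\eta_{x,i}$, $i\in\{E,W,N,S\}$, for the links of $x$. For $\kappa\ge1$ and $n\in\N$, add to the action the springs
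\begin{equation}\label{spring}
\kappa\sum_{x,i}(n\tau_{x,i}-\eta_{x,i})^2 .
\end{equation}
Restrict the fields to be continuous across the sides, and the links to equal $n\tau_{x,i}$. This gives back the Neumann model on the large square, which is thus more ordered than the network.

\begin{lemma}\label{grow}
For every $\delta\in(0,1)$ there are $R,n_0\in\N$ and $c_0,C_1>0$ with the following property. If $K(\ell)\le1-\delta$, then $q(R\ell)\ge q(\ell)/C_1$. Moreover, either $q(R\ell)\ge2q(\ell)$, or $\ell$ is $(n_0,c_0)$-locked.
\end{lemma}

\begin{proof}
Use the network of $R\times R$ cells, with $n=1$ and $\kappa=1/\delta$.

\emph{Step 1: Fourier representation.} A \emph{flow} $j$ assigns four outflows $j_x\in\R^4$ to each cell, with opposite values on the two faces of an interior side. Put
\[
W(j)=\prod_x\chi_\ell(j_x\cdot\tau)\,e^{-|j_x|^2/2\kappa}.
\]
By periodicity, $W(j)=0$ unless the total outflow $k_x$ of each cell is an integer. Given integers $k=(k_x)$ and outflows $\beta$ through the outer sides, the flows with these data form a translate of the space of circulations, if there are any. Let $I(k,\beta)$ be the Lebesgue integral of $W$ over this set. Poisson summation in the constant mode of each cell, followed by integration over the links, gives
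\[
\big\la e^{i\beta\cdot\eta}\big\ra_{\rm net}=\frac{\sum_kI(k,\beta)}{\sum_kI(k,0)} .
\]
Let $\beta$ equal $1/(4R)$ on each outer side. Then the left-hand side is at most $q(R\ell)$.

By \eqref{RS} and the parallelogram law, $W(j+j')W(j-j')\ge W(j)^2W(j')^2$. Let $j^*$ be any flow with data $(k,\beta)$. Symmetrizing the integral over circulations $j'$ gives $I(k,\beta)\ge W(j^*)I(0,0)$. Keeping only the terms with $k=\delta_x$, we obtain
\begin{equation}\label{rec}
q(R\ell)\ge\frac1{\mathcal Z}\sum_xW(j^x),\qquad\mathcal Z=\frac{\sum_kI(k,0)}{I(0,0)},
\end{equation}
for any choice of flows $j^x$ with a unit source at $x$ and outflow $\beta$.

\emph{Step 2: the cost of one charge.} Measure lengths in units of one cell, and let $x$ lie in the central square of side $R/2$. Let $E$ be the gradient field with a unit source at the center of $x$ and uniform outflow through the boundary. By the method of images,
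\[
E(z)=\frac{z-x}{2\pi|z-x|^2}+E'(z),\qquad|E'|\le C/R,\quad|\nabla E'|\le C/R^2 .
\]
Let $j^x$ be the flux of $E$ through the sides. Add bounded circulations around the corners of $x$, so that its four outflows equal $1/4$. The factor $\chi_\ell$ of the cell $x$ is then exactly $q(\ell)$.

In any other cell $y$ the outflows sum to zero, and
\[
j_y\cdot\tau=\tfrac{j_E-j_W}2(\tau_E-\tau_W)+\tfrac{j_N-j_S}2(\tau_N-\tau_S)+\tfrac{j_E+j_W}2(\tau_E+\tau_W-\tau_N-\tau_S).
\]
The three combinations of $\tau$ are uncorrelated, by the symmetries of the square. Up to errors $O(|y-x|^{-2})$, their coefficients are $E_1(y)$, $E_2(y)$ and $0$. Also $\sum_{y\ne x}|E(y)|^2=\frac1{2\pi}\log R+O(1)$. Hence
\[
\sum_{y\ne x}\Var(j_y\cdot\tau)\le4K(\ell)\log R+C,\qquad\sum_y|j_y|^2\le\frac1\pi\log R+C .
\]
By \eqref{gauss}, $W(j^x)\ge c\,q(\ell)R^{-2K(\ell)-\delta/2\pi}$, with an absolute constant $c$. There are at least $cR^2$ choices of $x$, so \eqref{rec} gives $q(R\ell)\ge cR^\delta q(\ell)/\mathcal Z$. We fix $R$ so large that
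\[
q(R\ell)\ge4q(\ell)/\mathcal Z .
\]

\emph{Step 3: the denominator.} Constants may now depend on $R$ and $\kappa$. Since $\chi_\ell\le1$, we have $\sum_kI(k,0)\le C$. By \eqref{gauss}, $I(0,0)\ge c$. Thus $\mathcal Z$ is bounded, which gives the first claim. If $\mathcal Z\le2$, then $q(R\ell)\ge2q(\ell)$.

Otherwise $\sum_{k\ne0}I(k,0)>c$. The Gaussian factor in $W$ lets us choose $n_0$ so that flows with some entry larger than $n_0/4$ contribute less than $c/2$. There is then a flow with $k\ne0$, with entries at most $n_0/4$, and with $W(j)\ge c'$. For a cell with $k_x\ne0$ we get $\chi_\ell(j_x\cdot\tau)\ge c'$. The variable $j_x\cdot\tau-k_x\bt$ has bounded free variance. So \eqref{move} gives $\chi_\ell(k_x\bt)\ge c_0$, with $1\le|k_x|\le n_0$.
\end{proof}

\subsection{The Peierls argument}

\begin{lemma}\label{peierls}
Given $n_0,c_0$, there are $r_*>0$, $P\in\N$ and $C$ with the following property. Suppose that $\chi_\ell(n\bt)\ge c_0$ for some $1\le n\le n_0$, and that $r(\ell)\le r_*$. Then the conclusion of Proposition \ref{pin}.1 holds with these $\ell$, $P$ and $C$. If $n=1$, then also $q(P\ell)\ge1/70$.
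\end{lemma}

\begin{proof}
We use the network \eqref{spring}, weakened once more. In each cell we let the interaction depend on $h+\theta_x$, where $\theta_x\in\R^N$ is a new variable with no quadratic action. We also insert the factor
\[
e^{t\cos\omega_x},\qquad\omega_x=-n(\theta_{x,1}-\theta_{x,2}),\qquad t=c_0/25 .
\]
This is a ferromagnetic model. The restriction $\theta_x=0$ gives back the network, so the Neumann model is again more ordered.

For the four links of a cell, let $\be$ be their mean and put $e_i=\eta_i-\be$. Let $d_i=n(\tau_i-\bt)$. Integrating out everything inside the cell leaves the weight
\[
w_t(\eta)=\Big\la\int d\omega\;e^{t\cos\omega}\,e^{-\frac\kappa2\sum_i(n\tau_i+\omega-\eta_i)^2}\Big\ra_\ell
\;\propto\;\Big\la e^{-\frac\kappa2|d-e|^2}\;\mathbb E_\Gamma\,e^{t\cos(\be-n\bt+\Gamma)}\Big\ra_\ell .
\]
Here $\Gamma$ is a centered Gaussian of variance $1/4\kappa$. The links have law proportional to $\prod_xw_t(\eta_x)$, modulo a common shift by $2\pi$. We shall choose the parameters in the order $P,s,v,\kappa,r_*$.

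\emph{Step 1: steep cells.} Call a cell \emph{steep} if $\max_i|e_i|>s$, where $s=1/(40P)$. Giving each cell its own copy of its links makes the model less ordered and the cells independent. In that model $e_i$ is $d_i$ plus an independent Gaussian of variance at most $1/\kappa$. The $d_i$ are uniformly sub-Gaussian and have variance at most $n_0^2r_*$. Given $v$, we can therefore take $\kappa\ge v^2$ and $r_*$ so small that $\la e^{ve_i}\ra\le4$.

By Proposition \ref{ineq}.1, for any set $T$ of cells and any choice of sides and signs,
\[
\Big\la\exp\Big(v\sum_{x\in T}\pm e_{x,i(x)}\Big)\Big\ra_{\rm net}\le4^{|T|} .
\]
Hence all cells of $T$ are steep with probability at most $(32e^{-vs})^{|T|}$.

\emph{Step 2: cells on the barrier.} Let $\Psi=w_t/w_0$. As $r_*\to0$, we have $d\to0$ in $L^2$. So, uniformly for $\max_i|e_i|\le1$,
\[
\Psi(\eta)=\big\la\mathbb E_\Gamma\,e^{t\cos(\be-n\bt+\Gamma)}\big\ra_\ell+o(1)\le1+t\,\chi_\ell(n\bt)\,e^{-1/8\kappa}\cos\be+t^2+o(1).
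\]
For $r_*$ small, it follows that $\Psi\le1-t^2$ in every non-steep cell with $\cos\be\le-1/10$.

On the other hand, $\la\prod_{x\in T}\Psi(\eta_x)^{-1}\ra_{\rm net}$ is the ratio of the partition function with $t=0$ on $T$ to the original one. This ratio is at most $1$, since $\la\cos\omega_x\ra\ge0$ in every ferromagnetic model. Hence all cells of $T$ are non-steep and have $\cos\be\le-1/10$ with probability at most $(1-t^2)^{|T|}$.

\emph{Step 3: bad blocks.} Group the cells into $P\times P$ \emph{blocks}. A block is \emph{good} if all its cells are non-steep and have $\cos\be>-1/5$, and \emph{bad} otherwise. In a block without steep cells, $\be$ varies by at most $4Ps=1/10$. If such a block is bad, then all its cells have $\cos\be\le-1/10$.

In any bad set of blocks, at least half are bad for the same one of the two reasons. By Steps 1 and 2, any $k$ given blocks are therefore all bad with probability at most $p^k$, where
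\[
p=2\max\big\{32P^2e^{-vs},\,(1-t^2)^{P^2}\big\}^{1/2}.
\]
Choosing first $P$ and then $v$ large makes $p$ as small as we wish.

\emph{Step 4: contours.} Along a nearest-neighbor path of good blocks, $\be$ moves in steps of at most $2s$ and avoids the set $\{\cos\le-1/5\}$. So it varies by less than $2\pi$.

Let $X,Y$ be the blocks containing the cells $x,y$, and measure distances in blocks. Let $\varrho$ be the least integer such that a good path joins the $\varrho$-neighborhoods of $X$ and $Y$, or $\operatorname{dist}(X,Y)$ if this is smaller. If $\varrho>k$, planar duality gives a $*$-connected set of bad blocks meeting every path between the two $k$-neighborhoods. This set meets a fixed shortest path from $X$ to $Y$, at some distance $k'$ from the nearer endpoint. It has at least $c(k+k')$ blocks, since a smaller set could be bypassed inside the square. For $p$ small, the usual count of connected sets gives
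\[
\mathbb P(\varrho>k)\le Ce^{-k}.
\]
Moreover $|\be_x-\be_y|\le2\pi+C\sum_z\max_i|e_{z,i}|$, where $z$ runs over the cells of the two $\varrho$-neighborhoods. The $e_{z,i}$ have bounded fourth moments by Step 1. H\"older's inequality gives $\Var(\be_x-\be_y)\le C$. In the more ordered Neumann model $\be_x=n\bt_x$, and the first claim follows.

\emph{Step 5: the case $n=1$.} Take a network consisting of one block, and a cell $x$ in it. If the block is good, then $\cos\be_x\ge\cos^2\be_x-6/25$. Since $\la\cos2\be_x\ra\ge0$, we have $\la\cos^2\be_x\ra\ge1/2$. Thus, for $p$ small,
\[
\la\cos\be_x\ra\ge\tfrac12-\tfrac6{25}-2p\ge\tfrac15 .
\]
The average of the outer links differs from $\be_x$ by a variable of variance at most $CP^2(r_*+1/\kappa)$. We may take this to be at most $1$. By \eqref{move}, $q(P\ell)\ge e^{-1}/25>1/70$.
\end{proof}

\subsection{Conclusion}

All constants below depend only on $q_0$.

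\paragraph{The charge is relevant.} The size $1$ is $(1,q_0)$-locked. Choose an integer $A_0>C_0$ in Lemma \ref{rect}.1. Then $K(A_0)\le1-\delta$ for some $\delta>0$. Cutting off one elementary cell and using \eqref{move} gives $q(A_0)\ge q_1>0$.

\paragraph{Many scales are locked.} Take $R,n_0,c_0,C_1$ from Lemma \ref{grow}, with $C_1\ge1$, and set $\ell_k=A_0R^k$. By Lemma \ref{sub}, $K(\ell_k)$ is non-increasing, so Lemma \ref{grow} applies for every $k$. If $m$ of the first $k$ scales are $(n_0,c_0)$-locked, then
\[
1\ge q(\ell_k)\ge q_1\,2^{k-m}C_1^{-m}.
\]
Hence $m\ge ck-C$.

\paragraph{Some locked scale is rigid.} Let $A=R^i$, and take $\eta$ and $b=R^{i'}\ge b_0$ as in Lemma \ref{rect}.2. By monotonicity, at most $(i+i')/\eta$ indices $k\ge i'$ have $K(\ell_k/b)-K(A\ell_k)>\eta$. So there is a locked scale $\ell_k$, with $k$ bounded in terms of $A,\eta,b$, for which this fails. By Lemmas \ref{rect} and \ref{sub},
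\[
K(\ell_k)\le C_0/A,\qquad r(\ell_k)\le C\big(C_0/A+\eta+b^{-2}\big).
\]
Both can be made arbitrarily small by taking $A$ large, then $\eta$ small and $b$ large. In particular we can arrange $r(\ell_k)\le r_*$. Lemma \ref{peierls} then proves Proposition \ref{pin}.1, with $\ell=\ell_k$.

\paragraph{Universal locking.} Consider a cell of size $mP\ell$ and one of its subcells $x$. By cutting, $\chi(\bt_x)\ge q(\ell)\ge q_1C_1^{-k}$. The boundary average $\bt$ of the large cell is an average over sides of subcells, so $\Var(\bt-\bt_x)\le C$ by the part just proved. By \eqref{move}, $q(mP\ell)\ge c_2>0$ for all $m$.

Now take $m=b\,\ell_{k'}$, with $b$ large and $K(\ell_{k'})$ small. By Lemma \ref{sub}, $r(mP\ell)$ is then below the threshold of Lemma \ref{peierls} for the parameters $(1,c_2)$. The last claim of that lemma gives Proposition \ref{pin}.2.\qed

\appendix

\section{Properties of the Determinant}\label{appA}

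\begin{lemma}\label{lemA}
Fix $\Lambda$. For every $A$ there is $C_A$ such that, for real $\phi$,
\[
|\cD(\phi;a)|\le\cD(\phi)\le C_A\exp\Big(-A\sum_p\phi_p^2\Big).
\]
Moreover, if $L=1$ and $\phi=t\mathbf 1_B$, then $t\sigma(t)>0$ for all $t\ne0$.
\end{lemma}

\begin{proof}
The first inequality follows from Proposition \ref{coleman}. Expanding the exponential there in positive terms also gives $\cD(\phi)\le\cD(|\phi|)$. We may thus assume $\phi\ge0$.

The operator $\sqrt\phi\,S\sqrt\phi$ is anti-self-adjoint, and its eigenvalues come in pairs $\pm i\mu_k$. If $\phi\ne0$, it is not Hilbert--Schmidt, so $\sum_k\mu_k^2=\infty$. For $z>0$,
\[
z^{-2}\log\cD(z\phi)=\text{const}(\phi)+\sum_k\big[z^{-2}\log(1+z^2\mu_k^2)-\mu_k^2\big],
\]
which decreases to $-\infty$ as $z\to\infty$. By Dini's theorem the divergence is uniform on the compact set $\{\phi\ge0:\sum_p\phi_p^2=1\}$. This proves the second inequality.

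The function $\sigma(t)$ is odd, and $\sigma'(0)=\int_{B\times B'}(2\pi^2|x-y|^2)^{-1}>0$. It is non-decreasing for $t\ge0$, by Proposition \ref{ineq}.1 applied to one flavor with the deterministic mass $t$. So it is positive for $t>0$.
\end{proof}

\section{Boundary Conditions: Proof of Lemma \ref{bc}}\label{appB}

\paragraph{Item 1.} Let $\cC$ be the variance form in the plane. For charges supported in $[-3,4]^2$, the forms $\cC$ and $\cC_{\mathrm{Neu}}$ are finite on the same set, namely on charges neutral in each flavor. There, $\cC_{\mathrm{Neu}}-\cC$ is a non-negative form with a smooth kernel. It can therefore be written as $\sum_k\rho(H_k)^2$, with $H_k\in C_c^\infty(\R^2;\R^N)$ and $\sum_k\|\nabla H_k\|_2^2\le C$.

Assume $F_B(a)>0$. Let $\mathbb E_a$ be the probability measure on $\rho$ obtained by normalizing the integrand in \eqref{gas}. For a test function $H$ put $b=-\Delta H/4\pi$, so that $\cC(b)=\|\nabla H\|_2^2/4\pi$. Completing the square, and using $F_B\le1$,
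\[
\mathbb E_a\,e^{s(\rho+a)(H)}=e^{s^2\cC(b)/2}\,\frac{F_B(a-sb)}{F_B(a)}\le\frac{e^{s^2\cC(b)/2}}{F_B(a)}\qquad(s\in\R).
\]
This tail bound gives
\[
\mathbb E_a\big[(\rho+a)(H)^2\big]\le C\|\nabla H\|_2^2\,\big(1-\log F_B(a)\big).
\]
By \eqref{gas} the Neumann partition function is at most the one in the plane. Jensen's inequality now yields
\[
F_{\mathrm{Neu}}(a)\ge F_B(a)\;\mathbb E_a\,e^{-\frac12\sum_k(\rho+a)(H_k)^2}\ge F_B(a)\,e^{-C(1-\log F_B(a))}.
\]

\paragraph{Item 2.} In the elementary cell, the field in the plane is the Dirichlet field plus an independent harmonic field $H$, whose value at the center we take in $[0,2\pi)^N$. Let $Z_\Pi(H)$ be the unnormalized Dirichlet expectation of $\Pi$ with the field shifted by $H$. By \eqref{gas}, $Z_1(H)\le Z_1(0)$.

Let $\widetilde H$ be $H$ times a fixed smooth cutoff that equals $1$ on $[-3,4]^2$ and vanishes near the boundary of the cell. The Dirichlet measure weighted by $\Phi_0^2$ is positive and symmetric under $h\mapsto-h$. The Cameron--Martin formula and Jensen's inequality give
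\[
Z_{\Phi_0^2}(H)\ge e^{-\|\nabla\widetilde H\|_2^2/8\pi}\,Z_{\Phi_0^2}(0).
\]
Averaging both bounds over $H$, we obtain $\la\Phi_0^2\ra_B\ge\mathbb E\big[e^{-\|\nabla\widetilde H\|_2^2/8\pi}\big]\,\la\Phi_0^2\ra_{\mathrm{Dir}}$. The expectation is a positive constant depending only on $N$.\qed

\end{document}
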